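# Large deviations for the Coulomb gas in dimension three and higher: joint mean-field and small-noise limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Brownian particles in $\mathbb R^d$, $d\ge3$, with Coulomb repulsion and no cut-off, when $N\to\infty$ and the noise variance $\varepsilon$ vanishes at the same time. For $\varepsilon\gg N^{-1/(d-1)}$ we prove a full large deviation principle for the empirical measure and the stochastic current. The rate functional is not the quadratic control cost known for regular interactions. It contains the additional term $\frac1{24}\iint\theta^3\,d\mathcal H^{d-1}dt$, where $\theta$ is the density of the charge carried by hypersurfaces. The exponent $1/(d-1)$ is sharp, and the two limits do not commute. For noise as small as $N^{-2/(d-2)}$, up to logarithms, the quadratic cost still gives an upper bound, which is exact at paths with bounded density.

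## 1. Introduction

A macroscopic equation describes the typical evolution of a large particle system, and a large deviation principle (LDP) assigns a cost to every other evolution. For weakly interacting diffusions the randomness can disappear in two ways, because the particles are many or because the noise is weak:

$$\begin{array}{ccc}N\text{ diffusions}&\xrightarrow{\ \varepsilon\to0\ }&N\text{ ODEs}\\ {\scriptstyle N\to\infty}\downarrow&&\downarrow{\scriptstyle N\to\infty}\\ \text{McKean–Vlasov equation}&\xrightarrow{\ \varepsilon\to0\ }&\text{Vlasov-type equation.}\end{array}$$

Orrieri [20] asked to what extent this diagram commutes. For Lipschitz interactions he proved that it does so at the level of large deviations. The empirical measure and the stochastic current satisfy an LDP on the scale $N/\varepsilon$, whatever the relation between $N$ and $\varepsilon$. The cost of a path is half the squared $L^2$ norm of the external force needed to produce it. We call this functional $I_0$.

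For fixed noise, the theory goes back to Dawson and Gärtner [7]; see also [4]. Herrmann and Tugaut [10] studied the exchange of the two limits, and Budhiraja and Conroy [3] extended the joint limit to more general regular coefficients. Singular forces have been treated at fixed noise in [12], in [5] for planar vortices, and in [11] for Riesz potentials less singular than Coulomb, with a lower bound at regular paths. For vanishing noise, the classical singular example is the one-dimensional Dyson Brownian motion [9]. For the Coulomb force in dimension $d\ge3$ the mean-field limit is due to Serfaty [21], but we know of no LDP in the joint limit.

Here we answer Orrieri's question for this force, and the answer is negative. If $\varepsilon N^{1/(d-1)}\to\infty$, a full LDP holds with the rate functional

$$I=I_0+\frac1{24}\int_0^T\!\!\int_{\Sigma_t}\theta_t^3\,d\mathcal H^{d-1}\,dt,$$

where $\theta_t\mathcal H^{d-1}|_{\Sigma_t}$ is the part of the charge lying on a rectifiable hypersurface at time $t$. If $\varepsilon N^{1/(d-1)}\to0$, this is false: we exhibit a charged sheet which is created and maintained at the smaller cost $I_0$.

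The new term has a simple origin. Across a sheet of density $\theta$ the normal field jumps from $-\theta/2$ to $\theta/2$. Suppose the noise blurs the sheet into a layer thicker than the spacing $N^{-1/(d-1)}$. The normal force felt by a particle of the layer is then uniformly distributed between these two values, and compensating it costs $\frac12\cdot\frac{\theta^2}{12}$ per unit mass. One has to show that no microstructure does better and that no fractal set contributes. This leads to the codimension-one David–Semmes problem, solved by Nazarov, Tolsa and Volberg [19]. Cubic density terms also appear in one dimension [9] and for the planar Cauchy transform [24]. There they come from algebraic identities which are not available for $d\ge3$.

As in [16, 20], we reduce large deviation bounds to the asymptotics of relative entropies. The proof then rests on three estimates.

The first is the computation of the lower semicontinuous envelope of the dissipation $\int|\nabla\Delta^{-1}\rho|^2\rho$. It uses the variational argument and maximum principle of Eiderman, Nazarov and Volberg [8], developed further in [13, 6].

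The second is a bound on the number of close pairs, valid under any tilt of bounded cost. It is a local uncertainty principle, in the spirit of those used for Lieb–Thirring inequalities [15].

The third shows that Coulomb energy cannot concentrate at small scales. It comes from Serre's compensated integrability [22], applied to projections of the positive stress tensor that he used for the Vlasov–Poisson equation [23].

Section 2 fixes the notation and states the analytic results. Section 3 contains the hypotheses and the main theorems. Sections 4 and 5 prove the upper and lower bounds. The analytic results are proved in the Appendix.

## 2. Notation and preliminaries

Throughout, $d\ge3$ and $n=d-1$. We write $a\lesssim b$ if $a\le Cb$, with $C$ depending only on $d$, on fixed exponents and on the data of the problem. For $\mathbf a,\mathbf a'\in(\mathbb R^d)^N$ we set $\langle\mathbf a,\mathbf a'\rangle=\frac1N\sum a_i\cdot a_i'$ and $\|\mathbf a\|^2=\langle\mathbf a,\mathbf a\rangle$. The Wasserstein distances are denoted by $W_1,W_2$, and relative entropy by $\mathrm H$.

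### 2.1 Potentials and densities

Let $g=c_d|x|^{2-d}$ solve $-\Delta g=\delta_0$, and let $K=-\nabla g$. Fix a smooth radial probability density $\eta$ which is positive exactly on the open unit ball. Put $\eta_r=r^{-d}\eta(\cdot/r)$ and $K_r=K*\eta_r$. Newton's theorem gives $|K-K_r|\le|K|\mathbf 1_{B_r}$. For a finite measure $\mu$ define

$$\Theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad M\mu=\sup_{r>0}\Theta_\mu(\cdot,r),\qquad R_r\mu=K_r*\mu,\qquad R_*\mu=\sup_{r>0}|R_r\mu|.$$

Summing over dyadic annuli gives

$$S_r\mu(x):=\frac1r\int_{B(x,r)}|x-y|^{2-d}d\mu(y)\lesssim\sum_{k\ge0}2^{-k}\Theta_\mu(x,2^{-k}r)\lesssim M\mu(x),\tag{2.1}$$

$$|R_r\mu(x')-R_r\mu(x)|\lesssim\sum_{k\ge0}2^{-k}\Theta_\mu(x,2^kr)\lesssim M\mu(x)\qquad\text{if }|x-x'|\lesssim r.\tag{2.2}$$

The energy and the weak form of the force are

$$\mathcal E(\mu)=\tfrac12\iint g(x-y)\,d\mu\,d\mu,\qquad \mathcal B(\mu,\phi)=\tfrac12\iint_{x\ne y}K(x-y)\cdot(\phi(x)-\phi(y))\,d\mu\,d\mu.$$

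**Definition 2.1.** A probability measure $\mu$ *has a field* if $\mathcal E(\mu)<\infty$ and there is $E_\mu\in L^2(\mu;\mathbb R^d)$ such that $\mathcal B(\mu,\phi)=\int E_\mu\cdot\phi\,d\mu$ for all $\phi\in C_c^\infty$. It is *admissible* if, in addition, $M\mu\in L^2(\mu)$.

By truncation, the identity extends to Lipschitz $\phi\in L^2(\mu)$. A bounded density $\rho$ is admissible, with $E_\rho=K*\rho$.

### 2.2 Results from the literature

Apart from standard facts on measures [17] and on the continuity equation [1], we use three theorems.

**(R) Rectifiability.** *Let $\mu$ be a finite measure. If $0<\limsup_{r\to0}\Theta_\mu(x,r)<\infty$ and $R_*\mu(x)<\infty$ on a Borel set $\Sigma$, then $\mu|_\Sigma$ is absolutely continuous with respect to $\mathcal H^n$ and is concentrated on a countably $n$-rectifiable set.*

This combines two results. By the Nazarov–Treil–Volberg theorem [25], every subset of $\Sigma$ of positive measure contains another one on which the Riesz transform is bounded in $L^2$. Such a set is rectifiable by [19, Thm. 1.1]. See [2, Sect. 4] for this combination. Smooth and sharp truncations of $K$ give transforms that differ by $O(M\mu)$.

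**(S) Compensated integrability** [22, Thm. 2.3]. *If $A$ is a smooth, compactly supported field of positive semidefinite symmetric matrices on $\mathbb R^n$, $n\ge2$, then*
$$\int(\det A)^{\frac1{n-1}}\lesssim\|\operatorname{div}A\|_{L^1}^{\frac n{n-1}}.$$

**(M) Modulated energy** [21, Prop. 1.1 and Sect. 3]. *Let $\rho$ be a bounded, compactly supported probability density, let $\mu^N$ be the empirical measure of $N$ distinct points, and put $\mathcal F=\frac12\iint_{x\neq y}g(x-y)\,d(\mu^N-\rho)^{\otimes2}$. There is a sequence $o_N\to0$, depending only on $d$ and on a bound for $\|\rho\|_\infty$, such that $\mathcal F+o_N\ge0$ and*
$$|\mathcal B(\mu^N-\rho,v)|\lesssim\|v\|_{W^{1,\infty}}(\mathcal F+o_N).$$

### 2.3 The relaxed dissipation

Let $h(s)=\frac12\int\operatorname{sgn}(s-y_1)\eta(y)\,dy$. For every unit vector $e$, the variable $h(y\cdot e)$ is uniform on $[-\frac12,\frac12]$ under $\eta(y)dy$. Hence it has mean $0$ and variance $\frac1{12}$. Let $\omega_n$ be the volume of the unit ball of $\mathbb R^n$.

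**Proposition 2.2.** *Let $\mu$ be admissible.*

(a) $\|R_*\mu\|_{L^2(\mu)}\lesssim\|E_\mu\|_{L^2(\mu)}+\|M\mu\|_{L^2(\mu)}$.

(b) *The limit $\theta_\mu(x)=\lim_{r\to0}\Theta_\mu(x,r)/\omega_n$ exists $\mu$-a.e. The restriction of $\mu$ to $\{\theta_\mu>0\}$ equals $\theta_\mu\mathcal H^n|_\Sigma$ for a rectifiable set $\Sigma$.*

(c) *Let $e(x)$ be a unit normal to $\Sigma$, chosen arbitrarily off $\Sigma$. For $\mu$-a.e. $x$, locally uniformly in $y$,*
$$\lim_{r\to0}R_r\mu(x+ry)=E_\mu(x)+\theta_\mu(x)\,h(y\cdot e(x))\,e(x).\tag{2.3}$$

Define
$$\mathcal D(\mu)=\int\Big(|E_\mu|^2+\frac{\theta_\mu^2}{12}\Big)d\mu$$
for admissible $\mu$, and $\mathcal D(\mu)=+\infty$ otherwise.

**Theorem 2.3.** (a) *Let $1<p<2$, and let $\rho_k$ be bounded probability densities converging narrowly to $\mu$. Suppose that $K*\rho_k=f_k+\xi_k$ with $\|\xi_k\|_{L^p(\rho_k)}\to0$. Then*
$$\liminf_k\int|f_k|^2\rho_k\ge\mathcal D(\mu).$$

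(b) *If $\mu$ is admissible, then $\mathcal D(\mu*\eta_r)\to\mathcal D(\mu)$ as $r\to0$, and*
$$\int\big((M\mu)^2+(R_*\mu)^2\big)d\mu\lesssim\mathcal D(\mu).\tag{2.4}$$

*In particular, $\mathcal D$ is the lower semicontinuous envelope of $\rho\mapsto\int|K*\rho|^2\rho$.*

Both statements are proved in the Appendix.

## 3. Statement of the problem and main result

Fix $T>0$ and a sequence $\varepsilon=\varepsilon_N\to0$ of positive numbers. We consider

$$dx_i=\big(F_i+b(x_i,\mu^N_t)\big)dt+\sqrt\varepsilon\,dW_i,\qquad F_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad\mu_t^N=\frac1N\sum_i\delta_{x_i(t)},\tag{3.1}$$

where the $W_i$ are independent Brownian motions. The discrete energy is $\mathcal E_N=\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j)$.

**Hypothesis 3.1 (Regular part of the drift).** There is $L$ such that $|b(x,\mu)-b(x',\mu')|\le L(|x-x'|+W_1(\mu,\mu'))$.

**Hypothesis 3.2 (Initial data).** The initial positions are deterministic and distinct. There is a bounded, compactly supported probability density $\mu_0$ such that $W_2(\mu_0^N,\mu_0)\to0$ and $\mathcal E_N(0)\to\mathcal E(\mu_0)$.

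The first hypothesis is that of [20], and it allows a harmonic confinement. The second holds for almost every independent sample from $\mu_0$. System (3.1) has a unique global solution, without collisions (see Lemma 4.1). We denote its law by $\mathbb P^N$.

The stochastic current is
$$J^N(\phi)=\frac1N\sum_i\int_0^T\phi(t,x_i)\circ dx_i.$$
We regard $X^N=(\mu^N,J^N)$ as a random element of the Polish space
$$\mathcal X=C([0,T];\mathscr P_1(\mathbb R^d))\times H^{-d-3}_{\rm loc}(\mathbb R^{1+d};\mathbb R^d).$$

We call $(\mu,J)\in\mathcal X$ a *transport pair* if $\mu$ starts from $\mu_0$, $J=v_t\mu_t\,dt$ with $v\in L^2(\mu_tdt)$, and $\partial_t\mu+\operatorname{div}(v\mu)=0$. The curve $\mu$ is then continuous for $W_2$. For transport pairs we set

$$I_0(\mu,J)=\frac12\int_0^T\!\!\int|v_t-b(\cdot,\mu_t)-E_{\mu_t}|^2d\mu_t\,dt\qquad\text{if $\mu_t$ has a field for a.e. }t,$$

$$I(\mu,J)=I_0(\mu,J)+\frac1{24}\int_0^T\!\!\int\theta_{\mu_t}^2\,d\mu_t\,dt\qquad\text{if $\mu_t$ is admissible for a.e. }t.$$

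In all other cases the functionals equal $+\infty$. We write $\mathsf B_\delta(X)$ for the open balls of $\mathcal X$.

**Theorem 3.3 (LDP).** *Assume Hypotheses 3.1 and 3.2.*

(i) *The functional $I$ has compact sublevel sets.*

(ii) *For every sequence $\varepsilon_N\to0$ and every open $\mathsf O\subset\mathcal X$,*
$$\liminf_N\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf O)\ge-\inf_{\mathsf O}I.$$

(iii) *Suppose that*
$$\varepsilon_NN^{1/(d-1)}\to\infty.\tag{A}$$
*Then, for every closed $\mathsf C\subset\mathcal X$,*
$$\limsup_N\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf C)\le-\inf_{\mathsf C}I.$$
*Thus $X^N$ satisfies a full LDP with good rate functional $I$.*

(iv) *There is $\gamma=\gamma(d)$ with the following property. Under the weaker condition*
$$\varepsilon_N\ge N^{-2/(d-2)}(\log N)^\gamma\quad\text{for large }N,\tag{B}$$
*the bound in* (iii) *holds with $I_0$ in place of $I$. Moreover, for every $X\in\mathcal X$,*
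$$\lim_{\delta\to0}\limsup_N\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf B_\delta(X))\le-I_0(X).$$

To see that (A) is sharp, let $a_t=(1-2t/T)_+$. Let $\mu^*_t$ be the image of the uniform measure on $[-\frac12,\frac12]^d$ under $(x',z)\mapsto(x',a_tz)$, and let $X^*$ be the associated transport pair. The cube is flattened into a square, which is then kept at rest.

**Theorem 3.4 (Sharpness).** *We have $I(X^*)=I_0(X^*)+T/48<\infty$. There are initial data satisfying Hypothesis 3.2 such that, whenever $\varepsilon_NN^{1/(d-1)}\to0$,*
$$\liminf_N\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf B_\delta(X^*))\ge-I_0(X^*)\qquad\text{for all }\delta>0.$$
*Consequently, treating $N$ and $\varepsilon$ as independent parameters, the quantity $c_\delta(N,\varepsilon)=-\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf B_\delta(X^*))$ satisfies*
$$\lim_{\delta\to0}\limsup_{N\to\infty}\limsup_{\varepsilon\to0}c_\delta+\frac T{48}\le\lim_{\delta\to0}\liminf_{\varepsilon\to0}\liminf_{N\to\infty}c_\delta.$$

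**Remark 3.5.** Under (B), parts (ii) and (iv) determine the exact cost of every path with $I=I_0$, and in particular of every path with bounded densities. This range contains $\varepsilon\asymp N^{-2/d}$, which is the Coulomb gas at fixed microscopic temperature [14]. We do not claim a full LDP when (A) fails.

## 4. Large deviations upper bound

Let $\mathbb Q^N$ have finite entropy with respect to $\mathbb P^N$. By Girsanov's theorem [26], under $\mathbb Q^N$,

$$dx_i=w_i\,dt+\sqrt\varepsilon\,dW_i,\qquad w_i=F_i+b_i+u_i,\qquad \mathsf H_N:=\frac\varepsilon N\mathrm H(\mathbb Q^N|\mathbb P^N)=\frac12\mathbb E\int_0^T\|u\|^2dt,\tag{4.1}$$

where $b_i=b(x_i,\mu_t^N)$ and $u$ is adapted. Conversely, for the law of any collision-free weak solution of this equation, $\mathsf H_N$ is at most the last expression.

In this section we assume $\sup_N\mathsf H_N<\infty$, possibly along a subsequence. Expectations refer to $\mathbb Q^N$, and constants may depend on this supremum.

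### 4.1 A priori estimates and tightness

**Lemma 4.1.** *We have*
$$\sup_t\mathbb E\,\mathcal E_N(t)+\mathbb E\sup_t\|\mathbf x(t)\|^2+\mathbb E\int_0^T(\|F\|^2+\|w\|^2)dt\lesssim1,\tag{4.2}$$
$$\mathsf H_N=\mathbb E\int_0^T\Big(\tfrac12\|w-b\|^2+\tfrac12\|F\|^2+\mathcal B\big(\mu^N_t,b(\cdot,\mu^N_t)\big)\Big)dt+\mathbb E\,\mathcal E_N(T)-\mathcal E_N(0).\tag{4.3}$$
*The laws of $X^N$ are tight. For $\phi\in C_c^\infty$, the difference $J^N(\phi)-\int_0^T\langle w,\phi(t,\mathbf x)\rangle dt$ tends to $0$ in $L^2$.*

*Proof.* Since $g$ is harmonic away from $0$, Itô's formula gives
$$d\mathcal E_N=-\langle F,w\rangle dt-\sqrt\varepsilon\langle F,dW\rangle.\tag{4.4}$$
By antisymmetry, $\langle F,b\rangle=\mathcal B(\mu^N,b)=O(\mathcal E_N)$. The drift in (4.4) is therefore at most $-\frac12\|F\|^2+C\mathcal E_N+\frac12\|u\|^2$. Localisation and Gronwall's lemma bound $\mathbb E\mathcal E_N(t)$ and $\mathbb E\int\|F\|^2$. Since $\|b\|\lesssim1+\|\mathbf x\|$, a pathwise Gronwall estimate gives the rest of (4.2). With $u=0$, the same argument excludes collisions and explosion in (3.1).

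Identity (4.3) follows by expanding $\|(w-b)-F\|^2$ and taking expectations in (4.4).

We have $W_1(\mu^N_s,\mu^N_t)\le\int_s^t\|w\|+\sqrt\varepsilon\|W(t)-W(s)\|$. Together with the second moments, this gives tightness of $\mu^N$.

The map $(t,x)\mapsto\delta_{(t,x)}$ is bounded in $H^{-d-2}(\mathbb R^{1+d})$, together with its first two derivatives. In that space, $J^N$ is the sum of $\frac1N\sum\int\delta_{(t,x_i)}w_i\,dt$, a martingale of mean square $O(\varepsilon/N)$, and an Itô correction $O(\varepsilon)$. Rellich's theorem concludes the proof. ∎

### 4.2 Distances between particles

Let $r_i=\min_{j\ne i}|x_i-x_j|$ and $N_\ell=\#\{i:r_i\le\ell\}$. The force $F_i$ may be small although $x_i$ has a close neighbour, because of cancellations. The next lemma shows that a cancellation cannot persist when the neighbour moves.

**Lemma 4.2.** *For each $a>0$ there is $\Lambda_a<\infty$ such that, for all $z\in\mathbb R^d$ and $\psi\in H^1(B_1)$,*
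$$a\int_{B_1}\psi^2\lesssim\mathcal Q:=\int_{B_1}|\nabla\psi|^2+\min\{a^2|z+K|^2,\Lambda_a\}\,\psi^2.$$
*The implicit constant depends only on $d$.*

*Proof.* Let $a\le1$ and $s=a^{1/(d-2)}$. On the half ball $U=B_s\cap\{y\cdot z\ge0\}$ we have $a^2|z+K|^2\ge a^2|K|^2\gtrsim s^{-2}$. Take $\Lambda_a=s^{-2}$, and let $\bar\psi$ be the mean of $\psi$ on $B_1$. The Hölder and Sobolev inequalities give
$$s^d\bar\psi^2\lesssim\int_U\psi^2+s^2\|\psi-\bar\psi\|^2_{L^{2d/(d-2)}}\lesssim s^2\mathcal Q.$$
Thus $a\bar\psi^2\lesssim\mathcal Q$, and Poincaré's inequality concludes this case.

Let $a\ge1$, take $\Lambda_a=a$, and let $y_0$ minimise $|z+K|$ on $\bar B_1$. The inverse of $K|_{\bar B_1\setminus0}$ is Lipschitz, so
$$|y-y_0|\lesssim|K(y)-K(y_0)|\le2|z+K(y)|.$$
Put $U=B_1\cap B(y_0,\frac12a^{-1/2})$ and $U'=B_1\cap B(y_0,a^{-1/2})$. The potential is $\gtrsim a$ outside $U$. Poincaré's inequality on the convex set $U'$ gives $a\int_U\psi^2\lesssim\int_{U'}|\nabla\psi|^2+a\int_{U'\setminus U}\psi^2$. ∎

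**Proposition 4.3.** *For every $\ell>0$,*
$$\mathbb E\int_\varepsilon^T\frac{N_\ell}N\,dt\lesssim\frac{N\ell^d}\varepsilon.\tag{4.5}$$

*Proof. Step 1: counting.* A closed ball of radius $\ell$ contains at most $m=5^d$ particles with $r_j>\ell/2$. Call $i$ *crowded* if $\bar B(x_i,\ell)$ contains more than $2m$ particles. Let $U_\ell$ be the number of uncrowded $i$ with $r_i\le\ell$.

A crowded ball contains more than $m$ particles with $r_j\le\ell/2$. Each of these lies in at most $m$ balls $\bar B(x_i,\ell)$ with $r_i>\ell/2$. Hence at most $N_{\ell/2}$ crowded indices have $r_i>\ell/2$, and $N_\ell\le U_\ell+2N_{\ell/2}$. Iterating,
$$N_\ell\le\sum_{k\ge0}2^kU_{2^{-k}\ell}.$$
Since $d>1$, it suffices to prove (4.5) for $U_\ell$.

*Step 2: an operator inequality.* For $i\ne j$, let $A_{ij}$ be the set of configurations in which $|x_i-x_j|\le\ell$ and $\bar B(x_i,\ell)$ contains at most $2m$ particles other than $x_j$. The second condition does not involve $x_j$.

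As a function of $x_j$, the force $F_i$ is a constant plus $\frac1NK(x_i-x_j)$. Apply Lemma 4.2 in the variable $x_j\in B(x_i,\ell)$, with $a=(N\varepsilon\ell^{d-2})^{-1}$. For some finite $\Lambda=\Lambda(N,\varepsilon,\ell)$ and all $\psi\in H^1(\mathbb R^{dN})$, we get
$$\frac\varepsilon{N\ell^d}\int_{A_{ij}}\psi^2\lesssim\int_{A_{ij}}\varepsilon^2|\nabla_j\psi|^2+(|F_i|^2\wedge\Lambda)\psi^2.$$

For fixed $i$, a configuration belongs to at most $2m+1$ sets $A_{ij}$. For fixed $j$ it belongs to $O(1)$ of them, because a set of diameter $\ell$ contains at most $2m$ of the corresponding points $x_i$. Also $U_\ell\le\sum_{i\ne j}\mathbf 1_{A_{ij}}$. Summing, we obtain $\int V\psi^2\le\frac\varepsilon2\int|\nabla\psi|^2$ for the bounded potential
$$V=\frac{c\,U_\ell}{N\ell^d}-\frac1{2\varepsilon}\sum_i(|F_i|^2\wedge\Lambda),\qquad c=c(d)>0.$$

*Step 3: the Feynman–Kac formula.* By Step 2, the semigroup generated by $\frac\varepsilon2\Delta+V$ is a contraction of $L^2$. Let $\mathbb W$ be the law of $\mathbf x(0)+\sqrt\varepsilon W$, and let $p$ be its density at time $\varepsilon$. Then
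$$\mathbb E_{\mathbb W}\exp\Big(\int_\varepsilon^TV\,dt-N\|\mathbf x(T)\|^2\Big)\le\|p\|_{L^2}\,\|e^{-|\cdot|^2}\|_{L^2}\le(C/\varepsilon)^{Nd/2}.$$
By (4.2), $\mathrm H(\mathbb Q^N|\mathbb W)\le\frac N{2\varepsilon}\mathbb E\int\|w\|^2\lesssim N/\varepsilon$. The entropy inequality gives $\mathbb E\int_\varepsilon^TV\,dt\lesssim N/\varepsilon$. The bound on $F$ in (4.2) now yields the claim. ∎

### 4.3 The energy does not concentrate

For a configuration of distinct points, put
$$\mathsf P(r)=r^{2-d}N^{-2}\,\#\{(i,j):|x_i-x_j|\le r\}.$$
Let $\mathsf P^\circ(r)=\mathsf P(r)-r^{2-d}/N$ be the contribution of the pairs $i\neq j$.

**Lemma 4.4.** *For $r>0$ and $0<\alpha\le1$,*
$$\mathsf P(r)\lesssim\mathsf P(\alpha r)+r^{1/d}\big(\alpha^{-2}\|F\|\big)^{n/d}.$$

*Proof.* Partition $\mathbb R^d$ into cubes $Q$ of side $r$. Let $m_Q=\mu^N(Q)$, and let $\mathsf C_Q$ be the covariance matrix of the normalised restriction of $\mu^N$ to $Q$. Then $\mathsf P(r)\lesssim r^{2-d}\sum m_Q^2$. Call $Q$ *thin* if the two smallest eigenvalues of $\mathsf C_Q$ are at most $(\alpha r)^2$.

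In a thin cube, at least half of the mass lies within $2\alpha r$ of a $(d-2)$-plane. This part of $Q$ is covered by $O(\alpha^{2-d})$ sets of diameter $\alpha r$. By the Cauchy–Schwarz inequality, the thin cubes contribute $O(\mathsf P(\alpha r))$.

If $Q$ is not thin, the principal $n\times n$ minors of $\mathsf C_Q$ have sum at least $(\alpha r)^{2n}$. Hence $\det(\pi\mathsf C_Q\pi^T)\gtrsim(\alpha r)^{2n}$ for one of the $d$ coordinate projections $\pi:\mathbb R^d\to\mathbb R^n$. Fix $\pi$, and let $\sum'$ run over the cubes with this property.

Take $0\le\zeta\in C_c^\infty(\mathbb R^n)$ with $\zeta\ge1$ on the ball of radius $\sqrt d$. With $\zeta_r=r^{-n}\zeta(\cdot/r)$ and $x_{ij}=x_i-x_j$, define
$$A(z)=\frac1{N^2}\sum_{i\ne j}\frac{\pi x_{ij}\otimes\pi x_{ij}}{|x_{ij}|^d}\int_0^1\zeta_r(z-\pi x_j-s\pi x_{ij})\,ds.$$
The divergence of $A$ is a constant multiple of $\frac1N\sum_i\pi F_i\,\zeta_r(z-\pi x_i)$, so $\|\operatorname{div}A\|_{L^1}\lesssim\|F\|$. Keeping only the pairs in a common cube gives the matrix inequality
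$$A\gtrsim r^{-n-d}\sum\nolimits' m_Q^2\,\mathbf 1_{\pi Q}\,\pi\mathsf C_Q\pi^T.$$
By Minkowski's inequality, $\det^{1/(n-1)}$ is superadditive on positive semidefinite matrices. Thus (S) yields
$$\sum\nolimits' m_Q^{2n/(n-1)}\lesssim\big(\alpha^{-2}r^n\|F\|\big)^{n/(n-1)}.$$
Since $\sum m_Q=1$, Hölder's inequality gives $\sum'm_Q^2\lesssim(\alpha^{-2}r^n\|F\|)^{n/d}$. Finally, $2-d+n^2/d=1/d$. ∎

**Proposition 4.5.** *Let $\mathcal E_N^r$ be the part of $\mathcal E_N$ due to pairs at distance at most $r$. If* (B) *holds with $\gamma$ large enough, then*
$$\lim_{r\to0}\limsup_N\mathbb E\int_0^T\mathcal E_N^r\,dt=0.$$

*Proof.* By (4.2), the time interval $[0,\varepsilon]$ is negligible. We use $\mathcal E_N^r\lesssim\sum_{k\ge0}\mathsf P^\circ(2^{-k}r)$.

Suppose that a cube of side $2ds$ contains $k\ge2$ particles. By comparison of volumes, at least half of them have $r_i\le Csk^{-1/d}$. Therefore
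$$k^2\le2\sum_{m=1}^N\#\{i\text{ in the cube}:r_i\le Csm^{-1/d}\}.$$
Two points at distance at most $s$ lie in the same cube of a randomly shifted grid with probability at least $\frac12$. Hence (4.5) gives
$$\mathbb E\int_\varepsilon^T\mathsf P^\circ(s)\,dt\lesssim\frac{s^2}\varepsilon\log N.\tag{4.6}$$

Let $\ell=(\varepsilon/N)^{1/d}$, which is at least $1/N$, and let
$$\tau_N=\ell^2/\varepsilon=\ell^{2-d}/N=(N^2\varepsilon^{d-2})^{-1/d}.$$
By (4.6), the scales below $\ell$ contribute $O(\tau_N\log N)$. Likewise $\mathbb E\int_\varepsilon^T\mathsf P(\ell)\lesssim\tau_N\log N$.

For $\ell\le s\le\frac12$, apply Lemma 4.4 along the scales $s_0=s$ and $s_{k+1}=\max(s_k^{1+1/(4d)},\ell)$. Each step reads
$$\mathsf P(s_k)\le C\mathsf P(s_{k+1})+Cs_k^{1/(2d)}(1+\|F\|).$$
The scales decrease doubly exponentially and reach $\ell$ after $O(\log\log N)$ steps. Consequently
$$\mathsf P(s)\lesssim(\log N)^C\mathsf P(\ell)+s^{1/(2d)}(1+\|F\|).$$
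Summing over the $O(\log N)$ dyadic scales between $\ell$ and $r$, we find
$$\mathbb E\int_\varepsilon^T\mathcal E^r_N\,dt\lesssim\tau_N(\log N)^{C+2}+r^{1/(2d)},$$
with $C=C(d)$. The first term vanishes under (B) if $\gamma$ is large. ∎

### 4.4 Lower bound on the entropy

Fix $1<p<d/n$. Put $\bar r_i=r_i\wedge1$ and $\mathsf s_N=\frac1N\sum_i(N\bar r_i^{\,n})^{-p}$. As in [21], we smear each charge at the scale of its nearest neighbour.

**Lemma 4.6.** *If deterministic configurations satisfy $\mu^N\to\mu$ narrowly and $\mathsf s_N\to0$, then $\liminf\|F\|^2\ge\mathcal D(\mu)$.*

*Proof.* We may assume that $\|F\|$ is bounded. Choose $\kappa=\kappa_N\to0$ with $\kappa^{-np}\mathsf s_N\to0$, and put $\rho=\frac1N\sum\eta_{\kappa\bar r_i}(\cdot-x_i)$. The balls $B_i=B(x_i,\kappa\bar r_i)$ are disjoint, and $\rho\to\mu$. Let $f=F_i$ on $B_i$, and let $\xi=K*\rho-f$.

For $y\in B_i$, Newton's theorem gives
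$$|\xi(y)|\lesssim\frac1{N(\kappa\bar r_i)^n}+\frac{\kappa r_i}N\sum_{j\ne i}|x_i-x_j|^{-d}\lesssim\frac1{N(\kappa\bar r_i)^n}+\kappa M\rho(y).$$
The last step uses that $0<|x_i-x_j|\le R$ implies $B_j\subset B(y,2R)$. By (6.2) in the Appendix,
$$\|\xi\|_{L^p(\rho)}\lesssim\kappa^{-n}\mathsf s_N^{1/p}+\kappa\big(\|F\|+\|\xi\|_{L^p(\rho)}\big).$$
Thus $\|\xi\|_{L^p(\rho)}\to0$, and Theorem 2.3(a) applies. ∎

**Lemma 4.7 (Chain rule).** *For a transport pair with $\int_0^T\mathcal D(\mu_t)dt<\infty$,*
$$\mathcal E(\mu_T)-\mathcal E(\mu_0)=-\int_0^T\!\!\int E_{\mu_t}\cdot v_t\,d\mu_t\,dt.$$

*Proof.* The kernel $g*\eta_r*\eta_r$ is smooth with bounded derivatives, so
$$\mathcal E(\mu_T*\eta_r)-\mathcal E(\mu_0*\eta_r)=-\int_0^T\!\!\iint R_r\mu_t(x+ry)\cdot v_t(x)\,\eta(y)dy\,d\mu_t(x)\,dt.$$
The left side converges because $g*\eta_r*\eta_r\le g$ tends to $g$. On the right, use (2.3) and $\int h(y\cdot e)\eta(y)dy=0$. The domination is provided by (2.2) and (2.4). ∎

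**Theorem 4.8.** *Suppose that $X^N$ converges in law to $X=(\mu,J)$ under $\mathbb Q^N$. Then $\liminf\mathsf H_N\ge\mathbb E\,I_0(X)$ under* (B)*, and $\liminf\mathsf H_N\ge\mathbb E\,I(X)$ under* (A).

*Proof.* Pass to a subsequence along which $\mathsf H_N$ converges to its lower limit. For quantities depending only on $X^N$ we may assume almost sure convergence, by Skorokhod's theorem. Fatou's lemma shows that $\sup_t\int|x|^2d\mu_t$ and $\int\mathcal E(\mu_t)dt$ are integrable, and that $\mathbb E\mathcal E(\mu_T)\le\liminf\mathbb E\mathcal E_N(T)$. By the Stratonovich chain rule, $X^N$ solves $\partial_t\mu+\operatorname{div}J=0$. Hence so does $X$.

Assume (B). After a continuous cut-off near the diagonal, the kernel of $\mathcal B$ is bounded and continuous for every Lipschitz field. Proposition 4.5 therefore gives, in $L^1$,
$$\int_0^T\mathcal B(\mu^N_t,\phi_t)dt\to\int_0^T\mathcal B(\mu_t,\phi_t)dt,\qquad\int_0^T\mathcal B(\mu^N_t,b(\cdot,\mu_t^N))dt\to\int_0^T\mathcal B(\mu_t,b(\cdot,\mu_t))dt\tag{4.7}$$
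for all $\phi\in C_c^\infty(\mathbb R^{1+d};\mathbb R^d)$.

Consider the continuous functional
$$Z_\phi(\mu,J)=J(\phi)-\int_0^T\!\!\int\big(b\cdot\phi+\tfrac12|\phi|^2\big)d\mu_t\,dt.$$
By Lemma 4.1, up to errors vanishing in $L^1$,
$$\tfrac12\int\|w-b\|^2dt\ge Z_\phi(X^N),\qquad\tfrac12\int\|u\|^2dt\ge Z_\phi(X^N)-\int\mathcal B(\mu^N_t,\phi_t)dt.$$
Take the maximum over a finite family of fields containing $0$, apply Fatou's lemma, and let the family increase to a countable dense set.

By the Riesz representation theorem, the first inequality shows that $X$ is almost surely a transport pair, with
$$\liminf\mathbb E\int\|w-b\|^2dt\ge\mathbb E\iint|v-b|^2d\mu_t\,dt.\tag{4.8}$$
The second then shows that $\phi\mapsto\int\mathcal B(\mu_t,\phi_t)dt$ is represented by an element of $L^2(\mu_tdt)$. Thus $\mu_t$ has a field for a.e. $t$, and the supremum over $\phi$ equals $I_0(X)$. This proves the first claim.

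Now assume (A), which implies (B). For $\lambda\ge1/N$, consider the fraction of indices with $(N\bar r_i^{\,n})^{-1}>\lambda$. By (4.5), its integral over $[\varepsilon,T]$ has expectation $O(\varepsilon^{-1}N^{-1/n}\lambda^{-d/n})$. Since $p<d/n$, it follows that $\mathbb E\int_\varepsilon^T\mathsf s_N\,dt\to0$.

Along a subsequence, $\mathsf s_N(t)\to0$ almost surely for a.e. $t$. Lemma 4.6 and Fatou's lemma give $\liminf\mathbb E\int\|F\|^2\ge\mathbb E\int\mathcal D(\mu_t)$. Inserting this, (4.7) and (4.8) in (4.3), we get
$$\lim\mathsf H_N\ge\mathbb E\Big[\iint\Big(\tfrac12|v-b|^2+\tfrac12|E_{\mu_t}|^2+\tfrac1{24}\theta_{\mu_t}^2+E_{\mu_t}\cdot b\Big)d\mu_tdt+\mathcal E(\mu_T)-\mathcal E(\mu_0)\Big].$$
By Lemma 4.7, the right side is $\mathbb E\,I(X)$. ∎

## 5. Large deviations lower bound

We use the inequality $\mathbb Q(A)\log(1/\mathbb P(A))\le\mathrm H(\mathbb Q|\mathbb P)+\log2$. It implies that, if $X^N\to X$ in probability under $\mathbb Q^N$, then
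$$\liminf_N\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf B_\delta(X))\ge-\limsup_N\mathsf H_N\qquad\text{for all }\delta>0.\tag{5.1}$$

### 5.1 Regular paths and their density

A transport pair $(\rho,v\rho)$ is *regular* if $\int_0^T\|v_t\|^2_{W^{1,\infty}}dt<\infty$. Then $\rho_t$ is the image of $\mu_0$ under the flow of $v$. Its density and its support are bounded uniformly in $t$, so $I=I_0$ at such a pair.

**Proposition 5.1.** *Let $X=(\rho,v\rho)$ be regular and let $\varepsilon_N\to0$. There are laws $\mathbb Q^N$ under which $X^N\to X$ in probability and $\limsup\mathsf H_N\le I(X)$.*

*Proof.* The field $E_t=K*\rho_t$ is bounded and uniformly continuous. Let $\mathbb Q^N$ be the law of
$$dx_i=(v_t(x_i)+\xi_i)\,dt+\sqrt\varepsilon\,dW_i,\qquad\xi_i=F_i-E_t(x_i).$$
It exists as a Girsanov transform of (3.1) with $b=0$.

Let $\mathcal F(t)$ be the modulated energy of $\mu_t^N$ relative to $\rho_t$. Itô's formula, applied after mollifying $g*\rho_t$, gives
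$$d\mathcal F\le\Big(-\|\xi\|^2-\mathcal B(\mu^N_t-\rho_t,v_t)+\frac\varepsilon2\|\rho_t\|_\infty\Big)dt-\sqrt\varepsilon\langle\xi,dW\rangle.$$
Hypothesis 3.2 implies $\mathcal F(0)\to0$. By (M) and Gronwall's lemma, $\mathbb E\int_0^T\|\xi\|^2dt\to0$.

Comparing each particle with the flow line of $v$ that has the same starting point, we obtain $\mathbb E\sup_tW_2^2(\mu^N_t,\rho_t)\to0$. The control is $u_i=(v_t-E_t-b(\cdot,\mu_t^N))(x_i)$, so $\frac12\mathbb E\int\|u\|^2\to I(X)$. The current converges by Lemma 4.1. ∎

**Proposition 5.2.** *If $I(X)<\infty$, there are regular pairs $X_k\to X$ with $\limsup I(X_k)\le I(X)$.*

*Proof. Step 1: mollification.* Let $X=(\mu,v\mu)$, and define
$$(\sigma_t,j_t)=\begin{cases}\big(\mu_0*\eta_t,\ \mu_0*(\tfrac xt\eta_t)\big),&0<t\le r,\\ \big(\mu_{t-r}*\eta_r,\ (v_{t-r}\mu_{t-r})*\eta_r\big),&r<t\le T.\end{cases}$$
This is a transport pair with bounded density, and it converges to $X$ as $r\to0$. On $(0,r]$ we have $|j|\le\sigma\le\|\mu_0\|_\infty$, so this interval costs $O(r)$. By Jensen's inequality, the remaining cost is at most
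$$\frac12\int_0^T\!\!\iint\big|v_t(x)-b(x+ry,\mu_t*\eta_r)-R_r\mu_t(x+ry)\big|^2\eta(y)dy\,d\mu_t(x)\,dt.$$
Since $I(X)<\infty$, we have $\int\mathcal D(\mu_t)dt<\infty$. By (2.2)–(2.4) and dominated convergence, the integral tends to $I(X)$. It remains to approximate $(\sigma,j)$ for fixed $r$.

*Step 2: Lipschitz velocities.* For $0<s\le a<r$ let
$$\tilde v_t=\mathbf 1_{t>s}\,\frac{j_t}{\sigma_t+a}.$$
This field belongs to $L^2(0,T;W^{1,\infty})$, and its flow transports $\sigma+a$ from time $s$ onwards. Let $\rho_t$ be the image of $\mu_0$ under this flow.

We have $\rho_t\le\sigma_t+a+q_t$, where $q_t=(\mu_0-\sigma_t)_+$ for $t\le s$, and $q_t$ is the image of $q_s$ for $t>s$. Since $q_s\le a^{-1}\|\mu_0\|_\infty(\sigma_s+a)$, we have $q_t\le C_r/a$. Choose $s=s(a)$ so small that $\sup_t\|q_t\|_{L^1}\le a^{2d+1}$. As $a\to0$, the densities $\rho_t$ then stay bounded in $L^{2d}$, and
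$$|\tilde v|^2\rho\le\frac{|j|^2}\sigma+|\tilde v|^2q,\qquad\iint|\tilde v|^2q\to0.\tag{5.2}$$

If $B_R$ contains the support of $\mu_0$, integration along flow lines gives
$$\int(|x|-R)_+^2\rho_t\le T\int_0^T\!\!\int_{|x|>R}|\tilde v|^2\rho.$$
By (5.2), the second moments of $\rho_t$ are uniformly integrable as $a\to0$. Moreover, $(\rho_t-\sigma_t)_+\le a+q_t$, and $\rho_t$ and $\sigma_t$ have the same mass. It follows that
$$\sup_t\int(1+|x|^2)|\rho_t-\sigma_t|\to0.$$
With the $L^{2d}$ bound, this gives $K*\rho_t\to K*\sigma_t$ uniformly.

Write $\tilde v\rho-j=\tilde v(\rho-\sigma)+(\tilde v\sigma-j)$. The Cauchy–Schwarz inequality for the first term, and dominated convergence for the second, give $\iint(1+|x|)|\tilde v\rho-j|\to0$.

Now expand the square in $I(\rho,\tilde v\rho)$. The upper limit of the kinetic term is at most $\frac12\iint|j|^2/\sigma$ by (5.2), and all other terms converge. Hence $\limsup_{a\to0}I(\rho,\tilde v\rho)\le I(\sigma,j)$. ∎

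### 5.2 A charged sheet below the threshold

**Proposition 5.3.** *We have $I(X^*)=I_0(X^*)+T/48<\infty$. There are initial data satisfying Hypothesis 3.2 with the following property. If $\varepsilon_NN^{1/n}\to0$, there are laws $\mathbb Q^N$ under which $X^N\to X^*$ in probability and $\limsup\mathsf H_N\le I_0(X^*)$.*

*Proof. Step 1: deterministic trajectories.* Let $\ell=N^{-1/n}$ and $\square=[-\frac12,\frac12]^n$. Choose $N$ points $x_i'\in\ell\mathbb Z^n$ which differ from $\square\cap\ell\mathbb Z^n$ only within distance $O(\ell)$ of $\partial\square$. Let the heights $z_i$ be independent and uniform on $[-\frac12,\frac12]$, and put $y_i(t)=(x_i',a_tz_i)$.

The conditional mean of $F_i(\mathbf y(t))$ given $z_i$ is
$$\bar F_i=\ell^n\sum_{j\ne i}k_t(x_i'-x_j',z_i),\qquad k_t(x',z)=\int_{-1/2}^{1/2}K(x',a_t(z-z'))\,dz'.$$
The horizontal part of $k_t$ is odd in $x'$ and is $O(|x'|^{-n})$. Its vertical part is $O(\min\{a_t^{-1}|x'|^{1-n},a_t|x'|^{-n-1}\})$. Writing $\delta_i=\operatorname{dist}(x'_i,\partial\square)$, we obtain, uniformly in $t$,
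$$|\bar F_i|\lesssim1+|\log(\delta_i\vee\ell)|.\tag{5.3}$$

The same bounds apply to the corresponding principal value integral, which is $E_{\mu_t^*}$. Also $M\mu^*_t\lesssim1$. Hence $I(X^*)<\infty$. The density $\theta$ equals $0$ before time $T/2$ and $1$ afterwards, which gives the term $T/48$.

For fixed $t$, the Riemann sums satisfy $\bar F_i-E_{\mu_t^*}(y_i(t))\to0$, uniformly away from $\partial\square$. For $a_t>0$ this follows from the integrable bound $|k_t|\lesssim a_t^{-1}|x'|^{1-n}$. For $a_t=0$ it follows from oddness.

If $a_t=0$, then $F_i=\bar F_i$. If $a_t>0$, independence gives
$$\mathbb E|F_i-\bar F_i|^2\lesssim\sum_{k\in\mathbb Z^n\setminus0}\mathbb E\big(|k|^2+a_t^2(z_1-z_2)^2/\ell^2\big)^{-n}.$$
This is uniformly bounded and tends to $0$. We can therefore fix heights for which $\mu^N_0\to\mu_0^*$ and $\int_0^T\|F(\mathbf y)-\bar F\|^2dt\to0$.

The initial energies converge, because the pairs at distance at most $r$ contribute $O(r)$, as their horizontal distances show. With the uniform integrability given by (5.3), we conclude that
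$$\frac12\int_0^T\|\dot{\mathbf y}-F(\mathbf y)-b\|^2dt\to I_0(X^*).$$

*Step 2: adding the noise.* Let $\kappa=(\varepsilon/\ell)^{1/2}$, which tends to $0$. Let $\mathbb Q^N$ be the law of $x_i=y_i+Z_i$, where the $Z_i$ are independent copies of $\sqrt\varepsilon W$ conditioned to stay in $B_{\kappa\ell}$ up to time $T$. The conditioning event has probability at least $c\exp(-C\varepsilon T/(\kappa\ell)^2)$. By Girsanov's theorem, the drift $\beta_i$ of $Z_i$ satisfies
$$\mathbb E\int_0^T|\beta_i|^2dt\lesssim\varepsilon+\frac{\varepsilon^2}{\kappa^2\ell^2}\to0.$$
Moreover,
$$|F_i(\mathbf x)-F_i(\mathbf y)|\lesssim\kappa\ell^{n+1}\sum_{j\ne i}|x_i'-x_j'|^{-d}\lesssim\kappa.$$
The cost of the control $u=\dot{\mathbf y}+\beta-F(\mathbf x)-b$ thus tends to $I_0(X^*)$. The measures converge by construction, and the currents converge by Lemma 4.1. ∎

### 5.3 Proofs of the main results

*Proof of Theorem 3.3.* Part (ii) follows from (5.1) and Propositions 5.1 and 5.2.

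For (iii) and (iv), take a subsequence realising the upper limit, which we may suppose finite. Let $\mathbb Q^N=\mathbb P^N(\,\cdot\mid X^N\in\mathsf C)$. Then $\mathsf H_N=-\frac\varepsilon N\log\mathbb P^N(X^N\in\mathsf C)$. By Lemma 4.1, a further subsequence of $X^N$ converges in law to a $\mathsf C$-valued variable. Theorem 4.8 gives the two bounds. For the local statement in (iv), condition instead on balls $\mathsf B_{\delta_N}(X)$ along a diagonal sequence with $\delta_N\to0$.

For (i), take $\varepsilon_N=1/\log N$ and suppose that $I(X_k)\le\alpha$. By (ii), there are $N_k\uparrow\infty$ such that conditioning $\mathbb P^{N_k}$ on $\mathsf B_{1/k}(X_k)$ gives $\mathsf H_{N_k}\le\alpha+1/k$. By tightness, a subsequence of $X_k$ converges to some $X$. Theorem 4.8 gives $I(X)\le\alpha$. ∎

*Proof of Theorem 3.4.* The first two assertions follow from Proposition 5.3 and (5.1).

The quantity $\limsup_N\limsup_\varepsilon c_\delta$ is attained along a sequence with $\varepsilon N^{1/n}\to0$, so it is at most $I_0(X^*)$. The quantity $\liminf_\varepsilon\liminf_Nc_\delta$ is attained along a sequence satisfying (A), so it is at least the infimum of $I$ on the closure of $\mathsf B_\delta(X^*)$. By lower semicontinuity, this infimum tends to $I(X^*)$ as $\delta\to0$. ∎

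## 6. Appendix

### 6.1 Two consequences of the maximum principle

Let $G\geq0$ be convex and $C^1$. Let $\nu\in L^q$, $q>d$, be nonnegative with compact support, and put $E=K*\nu$. The first variation of $\nu\mapsto\int G(E)\,d\nu$ is
$$\Phi(x)=G(E(x))+\int K(y-x)\cdot\nabla G(E(y))\,d\nu(y).$$
This function is continuous, and it is subharmonic off the support of $\nu$. The use of this fact at a minimiser is due to [8]. Truncated $L^p$ functionals like the next one appear in [6].

**Lemma 6.1.** *Let $1<p<2$ and $0\le\rho\in L^1\cap L^\infty$. There is $A=A(d,p)$ such that, for all $t>0$,*
$$\rho\{M\rho>At\}\lesssim t^{-p}\int(|K*\rho|-t)_+^p\,\rho.\tag{6.1}$$
*Moreover,*
$$\|M\rho\|_{L^p(\rho)}\lesssim\|K*\rho\|_{L^p(\rho)}.\tag{6.2}$$

*Proof.* Estimate (6.2) follows by integrating (6.1), used with a smaller exponent, against $t^{p-1}dt$. In (6.1) we may assume, by homogeneity and truncation, that $t=1$ and that $\rho$ has compact support.

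*Step 1: a variational problem.* Let $G(z)=(|z|-1)_+^p$ and $q=2d$. Over $0\le a\in L^q(\rho)$, minimise
$$\int G(K*(a\rho))\,a\rho+\int(a-1)^q\rho.$$
A minimiser exists, since $a\mapsto K*(a\rho)$ is compact with values in $C_0(\mathbb R^d)$. For this minimiser put
$$\nu=a\rho,\qquad E=K*\nu,\qquad m=G(E)\nu+(a-1)^q\rho.$$
Comparison with $a=1$ gives $m(\mathbb R^d)\le\int G(K*\rho)\rho$.

The Euler–Lagrange equation is $\Phi=q(1-a)^{q-1}$, $\nu$-a.e. Thus $\Phi\le q$ on $\operatorname{supp}\nu$. Since $\Phi$ vanishes at infinity, the maximum principle gives $\Phi\le q$ everywhere. We also have
$$(q-\Phi)\nu+(1+|E|^p)\nu\lesssim\rho+m.\tag{6.3}$$

*Step 2: a local estimate.* Fix $x\in\mathbb R^d$ and $R>0$, and put
$$\varphi(y)=e^{-|y-x|/R},\qquad Y=\int\varphi\,d(\rho+m),\qquad\Psi(r)=\int\Theta_\nu(y,r)^p\varphi(y)\,d\nu(y).$$
We claim that $\Psi^*:=\sup_{r\le R}\Psi(r)\lesssim Y$. Note that $\Psi^*<\infty$, because $\nu\in L^1\cap L^q$.

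For $r\le R$, test $\Phi$ against $\varsigma=(\varphi\nu)*\eta_r-\varphi\nu$. By (6.3),
$$\int\Phi\,d\varsigma\le\int(q-\Phi)\varphi\,d\nu\lesssim Y.$$
On the other hand, the definition of $\Phi$ gives
$$\int\Phi\,d\varsigma=\int\big(G(E)*\eta_r-G(E)\big)\varphi\,d\nu+\int\nabla G(E)\cdot\big((K_r-K)*(\varphi\nu)\big)\,d\nu.$$
For $|y-z|\le r$ we have $|\varphi(y)-\varphi(z)|\lesssim\varphi(y)|y-z|/r$. Hence
$$|(K_r-K)*(\varphi\nu)|\lesssim\varphi\,\big(|E*\eta_r|+|E|+S_r\nu\big).$$

Put $V_r=|E|^p*\eta_r$. We have
$$G(E)*\eta_r\ge2^{1-p}V_r-1,\qquad|E*\eta_r|^p\le V_r,\qquad|\nabla G(E)|\le p|E|^{p-1}.$$
Young's inequality, (6.3) and (2.1) now give, for every $\delta>0$,
$$\int V_r\varphi\,d\nu\le C_\delta Y+\delta\int(S_r\nu)^p\varphi\,d\nu\le C_\delta Y+C\delta\Psi^*.$$

Gauss's law on the spheres with radii between $r/4$ and $r/2$ gives $\Theta_\nu(y,r/4)^p\lesssim V_r(y)$. Partitioning space into cubes $Q$ of diameter $r/5$, with centres $y_Q$, we also have
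$$\Psi(r)\lesssim r^{-np}\sum_Q\varphi(y_Q)\nu(Q)^{1+p}\lesssim\Psi(r/4).$$
Therefore $\Psi^*\le C_\delta Y+C\delta\Psi^*$, and a small $\delta$ proves the claim.

*Step 3: conclusion.* Call $x$ *good* if $m(B(x,s))\le2^{-q}\rho(B(x,s))$ for all $s>0$. By Besicovitch's covering theorem, the points that are not good have $\rho$-measure $O(m(\mathbb R^d))$.

At a good point, choose $R$ with $\Theta_\rho(x,R/2)\ge\frac12M\rho(x)$. Jensen's inequality gives $\nu(B(x,R/2))\ge\frac12\rho(B(x,R/2))$. Hence $\Psi(R)\gtrsim R^nM\rho(x)^{1+p}$, whereas $Y\lesssim R^nM\rho(x)$. By Step 2, $M\rho(x)\le A$ for a constant $A(d,p)$. ∎

Let $K^\#$ be the Coulomb kernel of the cylinder $\mathbb T^n\times\mathbb R$, where $\mathbb T=\mathbb R/\mathbb Z$. It is odd and tends to $\pm\frac12e_d$ as $x_d\to\pm\infty$. The difference $K^\#-K$ is harmonic on $(-1,1)^n\times\mathbb R$. The next lemma says that one-dimensional layers are optimal.

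**Lemma 6.2.** *Let $G$ be radial, convex and $C^1$, with $G(0)=0$ and $G>0$ elsewhere. For every bounded, compactly supported $\nu_0\ge0$ on $\mathbb T^n\times\mathbb R$, with mass $|\nu_0|$,*
$$\int G(K^\#*\nu_0)\,d\nu_0\ge\int_0^{|\nu_0|}G(te_d/2)\,dt.$$

*Proof.* Fix $0<\lambda<1$. Over the weakly compact set $\{0\le\nu\le\nu_0\}$, minimise
$$\int G(K^\#*\nu)\,d\nu-\lambda\int_0^{|\nu|}G(te_d/2)\,dt.$$
It suffices to show that the minimiser is $0$. Suppose that it is some $\nu\ne0$, and put $G_\infty=G(|\nu|e_d/2)>0$. Define $\Phi$ as above, with $K^\#$ in place of $K$.

Variations which remove mass give $\Phi\le\lambda G_\infty$ on $\operatorname{supp}\nu$. Thus $(\Phi-\lambda G_\infty)_+$ is bounded and subharmonic on the whole cylinder. Its horizontal average is convex and bounded, hence constant. Its Laplacian is therefore a nonnegative measure with zero horizontal averages, so the function is harmonic. It is also nonnegative and vanishes somewhere. Hence it vanishes identically, and $\Phi\le\lambda G_\infty$ everywhere.

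However, the limits of $\Phi$ at the two ends of the cylinder are $G_\infty\mp\frac12\int\partial_dG(K^\#*\nu)\,d\nu$. Their mean is $G_\infty$, a contradiction. ∎

### 6.2 Proof of Proposition 2.2

We follow the usual proof of Cotlar's inequality for non-doubling measures. For the part of zero density, compare [18].

Fix a smooth radial $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$, and put $\chi_{x,r}=\chi((\cdot-x)/r)$. By the definition of $E_\mu$ and antisymmetry,
$$\int\chi_{x,r}(E_\mu-R_r\mu)\,d\mu=\frac12\iint(K-K_r)(y-z)\big(\chi_{x,r}(y)-\chi_{x,r}(z)\big)\,d\mu\,d\mu.\tag{6.4}$$
The right side is $O(\int_{B(x,2r)}S_r\mu\,d\mu)$.

Call $r$ *doubling* at $x$ if $\mu(B(x,2r))\le2^{d+1}\mu(B(x,r))$. For $\mu$-a.e. $x$ and every $r$, there is a largest doubling radius $r'$ of the form $2^{-k}r$, $k\ge0$. Indeed, otherwise $s^{-d}\mu(B(x,s))\to0$ as $s\to0$, and this happens only on a $\mu$-null set. Along the non-doubling radii $\Theta_\mu$ decreases geometrically, so
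$$|R_r\mu(x)-R_{r'}\mu(x)|\lesssim\Theta_\mu(x,r).\tag{6.5}$$

Let $\mathcal M_\mu$ be the centred Hardy–Littlewood maximal operator of $\mu$. Formula (6.4) at radius $r'$, together with (2.1), (2.2) and (6.5), gives
$$R_*\mu\lesssim M\mu+\mathcal M_\mu(|E_\mu|+M\mu).$$
This proves (a). Part (b) follows from (a), (R) and the existence of densities for rectifiable measures.

We turn to (c). Suppose first that $\theta_\mu(x)=0$ and $M\mu(x)<\infty$. We may take $x$ to be a Lebesgue point of $E_\mu$ and of every function $\sup_{s\le1/k}\Theta_\mu(\cdot,s)$, $k\in\mathbb N$. By (2.1), the mean of $S_r\mu$ on $B(x,2r)$ tends to $0$. The middle term of (2.2) also tends to $0$. Hence (6.4) gives $R_r\mu(x)\to E_\mu(x)$ along doubling radii. Then (6.5) and (2.2) give (2.3).

Suppose now that $\theta=\theta_\mu(x)>0$. For a.e. such $x$, the measures $\mu_{x,r}=r^{-n}\mu(x+r\,\cdot)$ converge vaguely to $\theta\mathcal H^n|_P$, where $P=e(x)^\perp$. We may assume that $M\mu(x)<\infty$ and that $x$ is a Lebesgue point of $E_\mu$ and $M\mu$. The bound on $M\mu(x)$ controls the tails, so, locally uniformly in $y$,
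$$R_r\mu(x+ry)-R_r\mu(x)=\int\big(K_1(y-z)-K_1(-z)\big)\,d\mu_{x,r}(z)\to\theta\,h(y\cdot e)\,e.\tag{6.6}$$
This limit vanishes on $P$.

Divide (6.4) by $r^n$. By (2.1), the pairs with $|y-z|<\delta r$ contribute $O(\delta)$. The right side therefore converges to the corresponding integral over $P\times P$. That integral is zero, because its integrand is odd under $(y,z)\mapsto(-y,-z)$. Thus $R_r\mu(x)\to E_\mu(x)$, and (6.6) gives (2.3). ∎

### 6.3 Proof of Theorem 2.3

In (a), we pass to a subsequence and assume that $\int|f_k|^2\rho_k\to\Lambda<\infty$.

*Step 1: the limit is admissible.* The function $M\mu(x)$ is jointly lower semicontinuous in $(x,\mu)$. Hence (6.1) gives
$$\mu\{M\mu>At\}\le\liminf_k\rho_k\{M\rho_k>At\}\lesssim\liminf_kt^{-p}\int(|f_k|-t)_+^p\rho_k.$$
Integrating against $t\,dt$ and using $p<2$, we obtain
$$\int(M\mu)^2d\mu\lesssim\Lambda.\tag{6.7}$$
In particular, $\mathcal E(\mu)<\infty$ by (2.1).

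By (6.2), $\int M\rho_k\,\rho_k$ is bounded. By (2.1), the pairs at distance less than $\delta$ then contribute $O(\delta)$ to $\mathcal B(\rho_k,\phi)$. Thus $\mathcal B(\rho_k,\phi)\to\mathcal B(\mu,\phi)$ for $\phi\in C_c^\infty$.

Along a further subsequence we have the vague limits $f_k\rho_k\rightharpoonup f\mu$, $|f_k|^2\rho_k\rightharpoonup m$ and $M\rho_k\,\rho_k\rightharpoonup m'$. Here $f\in L^2(\mu)$ and $m\ge|f|^2\mu$ [1, Thm. 5.4.4]. Therefore $\mu$ is admissible, with $E_\mu=f$. It remains to prove that
$$\frac{dm}{d\mu}(x)-|E_\mu(x)|^2\ge\frac{\theta_\mu(x)^2}{12}\qquad\text{for $\mu$-a.e. }x\in\Sigma.\tag{6.8}$$

*Step 2: blow-up.* Fix $x\in\Sigma$ at which (2.3) holds and $\mu$ has a tangent plane. We also require that $x$ be a Lebesgue point of $E_\mu$, and that $m$ and $m'$ have finite derivatives with respect to $\mu$ at $x$. Write $\theta=\theta_\mu(x)$ and $c=E_\mu(x)$, and let $\beta$ be the left side of (6.8). Choose coordinates in which $P=\{y_d=0\}$, and let $Q=(-\frac12,\frac12)^d$.

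Replace $\rho_k(y)$ by $r_k\rho_k(x+r_ky)$, and replace $f_k,\xi_k$ by $f_k(x+r_ky),\xi_k(x+r_ky)$. This preserves the relation $K*\rho_k=f_k+\xi_k$. If $r_k\to0$ slowly enough, then:

- $\rho_k\to\theta\mathcal H^n|_P$ vaguely;
- $R_\delta\rho_k\to c+\theta h(y_d/\delta)e_d$ locally uniformly, for each rational $\delta>0$;
- $\int_Q|\xi_k|\rho_k\to0$, and $\int_QM\rho_k\,\rho_k$ is bounded;
- $\limsup\int_Q|f_k-c|^2\rho_k\le\theta\beta$.

*Step 3: periodisation.* Let $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$. Regard $\nu_k=\chi\rho_k$ as a density on the cylinder, and put $E_k^\#=K^\#*\nu_k$. For small $\delta$, on the support of $\chi$,
$$E_k^\#-\chi(f_k-c)=E_k^\#*\eta_\delta-\chi(R_\delta\rho_k-c)+\chi\xi_k+\Big[(K-K_\delta)*(\chi\rho_k)-\chi\,(K-K_\delta)*\rho_k\Big].$$
We estimate the four terms in $L^1(\nu_k)$. The second and third tend to $0$. By (2.1), the fourth is pointwise at most $C_\chi\delta M\rho_k$.

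The first term converges uniformly to $\eta_\delta*K^\#*(\theta\chi\mathcal H^n|_P)$. If $\chi$ is replaced by $1$, this field vanishes on $P$. At height $z\ne0$, the field of a periodic surface density is given by a Fourier multiplier of modulus at most $e^{-2\pi|k||z|}\le1$. Therefore the limiting field has norm at most $\theta\|1-\chi(\cdot,0)\|_{L^2(\mathbb T^n)}$ in $L^2(\mathbb T^n\times\{0\})$. Letting $\delta\to0$, we obtain
$$\limsup_k\int|E_k^\#-\chi(f_k-c)|\,d\nu_k\le\theta^2\|1-\chi(\cdot,0)\|_{L^2(\mathbb T^n)}.$$

Apply Lemma 6.2 with $G_L(z)=|z|^2$ for $|z|\le L$, and $G_L(z)=2L|z|-L^2$ otherwise. This function is $2L$-Lipschitz and is at most $|z|^2$. We find
$$\int_0^{\theta\int\chi(\cdot,0)}G_L(te_d/2)\,dt\le\theta\beta+2L\theta^2\|1-\chi(\cdot,0)\|_{L^2(\mathbb T^n)}.$$
Let $\chi\uparrow\mathbf 1_Q$, and then $L\to\infty$. This gives $\theta^3/12\le\theta\beta$, which is (6.8). Part (a) is proved.

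*Step 4: proof of (b).* By (2.2), Proposition 2.2 and dominated convergence,
$$\mathcal D(\mu*\eta_r)=\iint|R_r\mu(x+ry)|^2\eta(y)dy\,d\mu(x)\to\mathcal D(\mu).$$
Estimate (6.7), applied to $\rho_k=\mu*\eta_{1/k}$, gives $\int(M\mu)^2d\mu\lesssim\mathcal D(\mu)$. Proposition 2.2(a) then gives (2.4). ∎

## References

[1] L. Ambrosio, N. Gigli, G. Savaré, *Gradient flows in metric spaces and in the space of probability measures*, 2nd ed., Birkhäuser, 2008.

[2] J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, A. Volberg, Rectifiability of harmonic measure, *Geom. Funct. Anal.* 26 (2016).

[3] A. Budhiraja, M. Conroy, Asymptotic behavior of stochastic currents under large deviation scaling with mean field interaction and vanishing noise, arXiv:2007.12956.

[4] A. Budhiraja, P. Dupuis, M. Fischer, Large deviation properties of weakly interacting processes via weak convergence methods, *Ann. Probab.* 40 (2012).

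[5] C. Chen, H. Ge, Sample-path large deviation principle for a 2-D stochastic interacting vortex dynamics with singular kernel, preprint, 2022.

[6] D. Dąbrowski, X. Tolsa, The measures with $L^2$-bounded Riesz transform and the Painlevé problem, arXiv:2402.08615.

[7] D. Dawson, J. Gärtner, Large deviations from the McKean–Vlasov limit for weakly interacting diffusions, *Stochastics* 20 (1987).

[8] V. Eiderman, F. Nazarov, A. Volberg, The $s$-Riesz transform of an $s$-dimensional measure in $\mathbb R^2$ is unbounded for $1<s<2$, *J. Anal. Math.* 122 (2014).

[9] A. Guionnet, O. Zeitouni, Large deviations asymptotics for spherical integrals, *J. Funct. Anal.* 188 (2002); A. Guionnet, First order asymptotics of matrix integrals, *Comm. Math. Phys.* 244 (2004).

[10] S. Herrmann, J. Tugaut, Mean-field limit versus small-noise limit for some interacting particle systems, arXiv:1409.1159.

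[11] E. Hess-Childs, Large deviation principles for singular Riesz-type diffusive flows, arXiv:2312.02904.

[12] J. Hoeksema, T. Holding, M. Maurelli, O. Tse, Large deviations for singularly interacting diffusions, arXiv:2002.01295.

[13] B. Jaye, F. Nazarov, M. C. Reguera, X. Tolsa, The Riesz transform of codimension smaller than one and the Wolff energy, arXiv:1602.02821.

[14] T. Leblé, S. Serfaty, Large deviation principle for empirical fields of Log and Riesz gases, *Invent. Math.* 210 (2017).

[15] D. Lundholm, J. P. Solovej, Hardy and Lieb–Thirring inequalities for anyons, *Comm. Math. Phys.* 322 (2013).

[16] M. Mariani, A Γ-convergence approach to large deviations, *Ann. Sc. Norm. Super. Pisa* 18 (2018).

[17] P. Mattila, *Geometry of sets and measures in Euclidean spaces*, Cambridge Univ. Press, 1995.

[18] P. Mattila, J. Verdera, Convergence of singular integrals with general measures, *J. Eur. Math. Soc.* 11 (2009).

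[19] F. Nazarov, X. Tolsa, A. Volberg, The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions, *Publ. Mat.* 58 (2014).

[20] C. Orrieri, Large deviations for interacting particle systems: joint mean-field and small-noise limit, arXiv:1810.12636.

[21] S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), *Duke Math. J.* 169 (2020).

[22] D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, *Ann. Inst. H. Poincaré C* 35 (2018).

[23] D. Serre, Compensated integrability. Applications to the Vlasov–Poisson equation and other models in mathematical physics, arXiv:1803.02641.

[24] X. Tolsa, J. Verdera, May the Cauchy transform of a non-trivial finite measure vanish on the support of the measure?, *Ann. Acad. Sci. Fenn. Math.* 31 (2006).

[25] A. Volberg, *Calderón–Zygmund capacities and operators on nonhomogeneous spaces*, CBMS 100, Amer. Math. Soc., 2003.

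[26] C. Léonard, Girsanov theory under a finite entropy condition, *Séminaire de Probabilités XLIV*, Springer, 2012.
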